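\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\BPn}{\mathrm{BP}\langle n\rangle}
\newcommand{\B}{\mathrm{B}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Disk}{\mathsf{Disk}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
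\newcommand{\fb}{\mathfrak{b}}
\newcommand{\lb}{\overline{\log}}

\begin{document}

\title{Adams Operations on Truncated Brown--Peterson Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much of the multiplication on $\BPn$ an Adams operation can preserve. Every $\E_3$-$\MU$-algebra form has $\E_2$-Adams operations. For $n\ge 3$ ($n\ge5$ at the prime $2$), no form has $\E_3$-Adams operations, and no form is an $\E_5$-ring. The obstruction comes from a congruence satisfied by maps of disk algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

The counterexamples to the telescope conjecture found by Burklund, Hahn, Levy and Schlank \cite{BHLS} are algebraic $K$-theory spectra $\mathrm{K}(\BPn^{h\Z})$, where $\Z$ acts through an Adams operation. How much multiplication these spectra inherit depends on how much the Adams operation preserves.

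Fix a prime $p$ and an integer $\ell>1$ prime to $p$. There is an $\E_\infty$-automorphism $\Psi$ of $\MU_{(p)}$ acting on $\pi_{2i}$ by $\ell^i$ \cite[Construction 5.3]{BHLS}. An \emph{$\E_k$-Adams operation} on a $p$-local $\E_k$-$\MU$-algebra $R$ is an equivalence of $\E_k$-$\MU$-algebras
\[
R\simeq \Psi^*R.
\]
Hahn and Wilson \cite{HW} constructed $\E_3$-$\MU$-algebra forms of $\BPn$. The Adams operations of \cite[\S5]{BHLS}, however, are only maps of $\E_1\otimes\mathbb{A}_2$-algebras, which leaves open whether $\E_2$ or $\E_3$ can be achieved. We show that the answer is exactly $\E_2$ once the height is large enough. Call the pair $(p,n)$ \emph{large} if $p$ is odd and $n\ge3$, or if $p=2$ and $n\ge5$.

\begin{theorem}[Corollary \ref{cor:e2}, Corollary \ref{cor:e3}, Theorem \ref{thm:e5}]\label{thm:main}
The following hold.
\begin{enumerate}
\item For all $p$ and $n\ge 0$, every $\E_3$-$\MU$-algebra form of $\BPn$ admits an $\E_2$-Adams operation.
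\item If $(p,n)$ is large, no $\E_3$-$\MU$-algebra form of $\BPn$ admits an $\E_3$-Adams operation.
\item If $(p,n)$ is large, no form of $\BPn$ is an $\E_5$-ring.
\end{enumerate}
\end{theorem}

Parts (2) and (3) rest on an idea of Devalapurkar, Hahn, Lawson, Senger and Wilson \cite{DHLSW}: in the presence of evenness, an $\E_{2k}$-map can be made equivariant for rotations of $\mathbb{C}^k$. They use this to construct algebras, and we use it to obstruct them. Summing over the torsion points of a torus shows that such a map commutes with the $K(1)$-local Frobenius lift to high $p$-adic accuracy (Theorem \ref{thm:cong}). An $\E_3$-Adams operation forces the kernel of $\MU_*\to\BPn_*$ to be swept out by $\E_6$-maps. The resulting congruences fail on the relation that kills $v_{n+1}$.

\begin{remark}
For $n\ge4$, Lawson \cite{Lawson} and Senger \cite{Senger} proved that $\BPn$ is not an $\E_{2(p^2+2)}$-ring. Part (3) replaces this bound by one independent of $p$, and includes $n=3$ at odd primes. By contrast, $\BPn$ has $\E_\infty$ forms for $n\le1$, and for $n=2$ at the primes $2$ and $3$ \cite{LN,HL}. We do not decide whether $\BPn$ can be an $\E_4$-ring, as $\mathrm{BP}$ is \cite{BM}. Parts (2) and (3) say nothing about $n=3,4$ at the prime $2$.
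\end{remark}

\subsection*{Attribution}
Proposition \ref{prop:disk} is an application of the method of \cite[Proposition 3.1, Theorem 4.1]{DHLSW}. Power operations have been used to obstruct products and orientations in \cite{Strickland,JN,Senger,CL,Sukarto}, and even cells have been used to build structured orientations in \cite{CM}. Comparing $\BPn$ with a Lubin--Tate theory and with its rationalization follows \cite[\S5]{BHLS}. The ring $\MW$ of Section \ref{sec:e5} is of the kind used in \cite{HRW}.

\section{Review of Forms and Power Operations}

Throughout, spectra are localized at $p$, we write $A_i=\pi_iA$, and $K$ is periodic complex $K$-theory with Bott class $\beta$.

\subsection{Definitions}

\begin{definition}
A \emph{base} is a connective $\E_\infty$-ring $E$ with $E_0=\Z_{(p)}$ whose homotopy groups are finitely generated, free and concentrated in even degrees. We fix a $p$-typical orientation of $E$, with formal group law $F$ and Araki elements $v_i$. Thus $[p](x)=\sum^F v_ix^{p^i}$, with $v_0=p$.

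A complex oriented ring $R$ is a \emph{form of $\BPn$} if $\Z_{(p)}[v_1,\dots,v_n]\to R_*$ is an isomorphism. The orientation does not matter, since $v_i$ is well defined modulo $(p,\dots,v_{i-1})$. An \emph{$\E_k$-$E$-algebra form} is an $\E_k$-$E$-algebra whose underlying ring is a form. We write $g\colon E\to R$ for its unit and $J$ for the kernel of $E_*\to R_*$. The classes $v_1,\dots,v_n$ give a splitting $E_*=R_*\oplus J$ of $R_*$-modules.
\end{definition}

\subsection{Thom spectra and Wilson spaces}

\begin{construction}\label{con:Q}
Let $R$ be an $\E_k$-algebra over an $\E_\infty$-ring $E$. The category of $E$-modules over $R$ is $\E_k$-monoidal \cite[2.2.2.4]{HA}. Let $Q_R$ be the component of the unit in its underlying groupoid. It comes with an $\E_k$-map $Q_R\to\B\GL_1E$. For a connected $\E_k$-space $Y$ and an $\E_k$-map $\xi\colon Y\to\B\GL_1E$, the $\E_k$-$E$-algebra maps $\mathrm{Th}(\xi)\to R$ correspond to $\E_k$-lifts of $\xi$ to $Q_R$ \cite[Theorem 3.5]{ACB}.

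The space $\Omega Q_R$ is the fiber of $\GL_1E\to\Omega^\infty R$ over $1$. So for a form $R$ over a base we obtain a map $\B^kQ_R\to\B^{k+1}\SL_1E$ which on $\pi_{i+k+1}$ is the inclusion $J_i\subseteq E_i$.
\end{construction}

Let $W_i=\Omega^\infty\Sigma^i\MU$.

\begin{theorem}[Wilson \cite{Wilson}, Ravenel--Wilson \cite{RW}]\label{thm:wilson}
For $i>0$, the homology of $W_i$ is free of finite type. For even $i$ it is polynomial on even classes, and the double suspension embeds its indecomposables as a summand of $H_{*+2}(W_{i+2})$.
\end{theorem}

Dually, for even $i$, every primitive class in $H^*(W_i)$ is the double suspension of a class on $W_{i+2}$. We give $W_i$ a $p$-local cell structure with one cell for each homology generator.

\subsection{Power operations}

Let $E$ be a base and put $\langle p\rangle(z)=[p](z)/z$. The quotient of $E^{-*}(\B C_p)$ by the transfer ideal is $\Gamma'=E_*[[z]]/\langle p\rangle(z)$. The Euler class of the reduced regular representation is $a=-z^{p-1}$ for odd $p$, and $a=z$ for $p=2$. The $\F_p^\times$-invariants of $\Gamma'$ form the ring $\Gamma=E_*[[a]]/\langle p\rangle$. In this ring $a$ is a nonzerodivisor, $\Gamma/a=E_*/p$, and
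\begin{equation}\label{eq:p}
p\equiv v_1a \pmod{a^2},\qquad p\equiv -v_2a^{p+1}\pmod{(v_1,a^{p+2})}.
\end{equation}
We write $\Gamma_R$ for the same construction on $R_*$. We need three standard facts \cite{Ando,AHS,Hopkins}.

\begin{enumerate}
\item[(P1)] The total power operation, normalized by Thom classes, is a ring map $P\colon E_*\to\Gamma$ which multiplies degrees by $p$. It satisfies $P(e)\equiv e^p\pmod a$.
\item[(P2)] Its value on the coordinate of $\mathbb{CP}^\infty$ is a homomorphism $h\colon F\to P_*F$ over $\Gamma$. This is the product of $\prod_{i=0}^{p-1}(x+_F[i](z))$ and a series with constant term $1$. We have $h(x)\equiv x^p\pmod a$, $h'(0)=a$, and $h(z)=0$ in $\Gamma'$.
\item[(P3)] If $A$ is a $p$-complete $\E_\infty$-$K$-algebra, then $A_0$ has a natural Frobenius lift $\psi$. Let $C$ be cyclic of order $p^i$, and let $P_C\colon A_0\to A^0(\B C)=A_0\otimes \mathrm{Rep}(C)$ be the power operation of its regular action. Then the character of $P_C(x)$ at a generator is $\psi^i(x)$.
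\end{enumerate}

Put $\cO=\pi_*(K\otimes E)^\wedge_p$. Since $v_1$ is a unit in $\cO$, we have $\cO[[a]]/\langle p\rangle=\cO$. Thus there is a map $\Gamma\to\cO$ sending $a$ to a unit multiple of $p$. The total power operation of $(K\otimes E)^\wedge_p$ is then a ring endomorphism of $\cO$ which extends both $P$ on $E_*$ and $\psi$ on $\cO_0$. We also call it $\psi$.

\section{Disk Algebras and Frobenius Lifts}

Let the torus $T=\mathrm{U}(1)^k$ act on $V=\mathbb{C}^k$. A $\Disk_{2k}^{\B T}$-algebra is a symmetric monoidal functor on the category of finite disjoint unions of $\B T$-framed $2k$-disks \cite{AF}, \cite[\S2]{DHLSW}. An $\E_\infty$-algebra gives one by restriction along $\pi_0$.

\subsection{Disk structures from evenness}

\begin{proposition}\label{prop:disk}
Let $E$ be a base and $d>0$. Every $\E_{2k}$-map $W_{2d}\to\SL_1E$ refines to a map of $\Disk_{2k}^{\B T}$-algebras.
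\end{proposition}

\begin{proof}
By \cite[Proposition 2.3, Lemma 2.4]{DHLSW}, a disk algebra map is a map of pointed local systems on $\B T$
\[
\Omega^\infty\Sigma^V\Sigma^{2d}\MU\to\Omega^\infty\Sigma^V\mathrm{sl}_1E.
\]
A Thom class for $V$ identifies the source with the constant system $W_{2d+2k}$. So we must lift a point of $\mathrm{Map}_*(W_{2d+2k},\B^{2k}\SL_1E)$ to the homotopy fixed points of an action of $T$. This space has no odd homotopy groups, by Theorem \ref{thm:wilson}, and $\B T$ has only even cells. Hence all obstruction groups vanish.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:cong}
Let $A$ and $A'$ be $p$-complete $\E_\infty$-$K$-algebras, and let $f\colon A\to A'$ be a $K$-linear map of $\Disk_{2k}^{\B T}$-algebras. Then for all $x\in A_0$ and $j\ge1$,
\[
f(\psi^jx)\equiv\psi f(\psi^{j-1}x)\pmod{p^{kj}}.
\]
\end{theorem}

\begin{proof}
The group $T$ acts on the disk $V$, so $f$ is a $T$-equivariant map for the trivial actions on $A$ and $A'$. For a finite $p$-subgroup $H\subset T$ we obtain a $\mathrm{Rep}(H)$-linear map $f_H\colon A^0(\B H)\to A'^0(\B H)$, compatible with restriction to subgroups. For $\gamma\in H$, let $f_\gamma(x)$ be the value at $\gamma$ of the character of $f_H(x)$.

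Suppose $\gamma$ generates a subgroup $C$ of order $p^i$. The point $(1,\dots,1)\in V$ has trivial stabilizer. The translates of a small ball around it therefore form a $C$-invariant open set, which as a $C$-object is a disjoint union of freely permuted disks. Naturality for its inclusion in $V$ gives a commutative square of $C$-objects
\[
\begin{array}{ccc}
A^{\otimes C}&\longrightarrow&A\\
{\scriptstyle f^{\otimes C}}\big\downarrow&&\big\downarrow{\scriptstyle f}\\
A'^{\otimes C}&\longrightarrow&A'.
\end{array}
\]
The horizontal maps are the $\E_\infty$-multiplications, because the two disk algebra structures factor through $\pi_0$. Thus $f_C(P_C(x))=P_C(f(x))$. Evaluating at $\gamma$ and using (P3) gives
\[
f_\gamma(\psi^ix)=\psi^if(x).
\]

Now let $H$ be the $p^j$-torsion subgroup of $T$, and let $N_i$ be the number of elements of order $p^i$ in $T$. The sum of the values of a character is divisible by $|H|=p^{kj}$. Hence so is
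\[
S_j:=\sum_{\gamma\in H}f_\gamma(\psi^jx)=\sum_{i=0}^jN_i\,\psi^if(\psi^{j-i}x).
\]
We have $N_0=1$, $N_1=p^k-1$, and $N_{i+1}=p^kN_i$ for $i\ge1$. Therefore
\[
f(\psi^jx)-\psi f(\psi^{j-1}x)=S_j-p^k\psi(S_{j-1}),
\]
and the right side is divisible by $p^{kj}$.
\end{proof}

\section{Linear Forms}

In this section $R$ is an $\E_3$-$E$-algebra form of $\BPn$ over a base $E$, with $n\ge1$. We isolate a rational condition on $R$ and derive its integral consequences.

\subsection{Definitions}

Up to homotopy there is a unique map $\mathrm{sl}_1E\to\Sigma^iH(E_i\otimes\Q)$ which induces rationalization on $\pi_i$. Composing with $g$, we attach to each pointed map $S\colon Y\to\B^4\SL_1E$ classes
\[
\lb_i S\in H^{i+4}(Y;R_i\otimes\Q),
\]
which are additive in $S$. Let $Z=\B^3Q_R$, and let $\iota\colon Z\to\B^4\SL_1E$ be the map of Construction \ref{con:Q}. The classes $\lb_i\iota$ vanish on homotopy groups.

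\begin{definition}
The form $R$ is \emph{linear} if $\lb_i\iota=0$ for all $i$.
\end{definition}

\begin{lemma}\label{lem:linear}
The form $R$ is linear in each of the following cases.
\begin{enumerate}
\item $E=\MU$ and $R$ admits an $\E_3$-Adams operation.
\item $R$ refines to an $\E_4$-$E$-algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
The homotopy groups of $Z$ are even. So $H^*(Z;\Q)$ is polynomial, and its indecomposables are dual to the rational homotopy groups. If $I$ is the augmentation ideal, it follows that $\lb_i\iota$ lies in $I^2\otimes R_i$.

In case (1), the Adams operation gives a self-equivalence $\sigma$ of $Z$ covering the automorphism $\Psi$ of $\B^4\SL_1E$. Therefore $\sigma^*\lb_i\iota=\ell^{i/2}\,\lb_i\iota$. On the other hand, $\sigma$ acts on $\pi_{j+4}Z$ by $\ell^{j/2}$. So it acts on the degree $i+4$ part of $I^N/I^{N+1}$ by $\ell^{i/2+2-2N}$. This differs from $\ell^{i/2}$ for all $N\ge2$, and hence $\lb_i\iota=0$.

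In case (2), $\iota$ is a loop map, so $\lb_i\iota$ is primitive. A primitive rational class on a connected loop space is determined by its effect on homotopy groups.
\end{proof}

\begin{proposition}\label{prop:six}
Suppose $R$ is linear, and let $y\in J_{2d}$. There is an $\E_6$-map $f\colon W_{2d}\to\SL_1E$ which sends the bottom class to $y$ and satisfies $f_*(\pi_*W_{2d})\subseteq J$.
\end{proposition}

\begin{proof}
By evenness, $y$ extends from the bottom cell to a map $\Phi\colon W_{2d+6}\to\B^6\SL_1E$. Put $f=\Omega^6\Phi$. Suppose that $f_*\pi_j\subseteq J$ for $j<i$, where $i>2d$ is even. We will achieve the same for $j=i$ without changing $\Phi$ on the $(i+5)$-skeleton. This suffices, by passage to the limit.

Put $Y=W_{2d+4}$ and $S=\Omega^2\Phi\colon Y\to\B^4\SL_1E$. The class $\lb_jS$ is primitive, so it vanishes exactly when $f_*\pi_j\subseteq J$. We first show that $\lb_iS$ is integral.

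Suppose $j\le i$ is even and that $S'\colon Y\to Z$ is a map for which $\iota S'$ agrees with $S$ on the $(j+2)$-skeleton. For $j=2d$ the constant map will do. The difference $S-\iota S'$ has a leading term $e\in H^{j+4}(Y;E_j)$. By linearity, the image of $e$ in $H^{j+4}(Y;R_j\otimes\Q)$ is $\lb_jS$. If $j<i$, this image vanishes, so $e$ has coefficients in $J_j$. We may then alter $S'$ on the $(j+4)$-cells by $e$, and extend over $Y$ by evenness, to obtain agreement on the $(j+4)$-skeleton. When we reach $j=i$, we find that $\lb_iS$ comes from $H^{i+4}(Y;R_i)$.

This integral class is primitive, because $H^*(Y\times Y)$ is torsion-free. By Theorem \ref{thm:wilson} it is the double suspension of a class in $H^{i+6}(W_{2d+6};R_i)$. Lift the latter to coefficients in $E_i$. By evenness, the lift is the leading term of a map $\Phi'\colon W_{2d+6}\to\B^6\SL_1E$ which is trivial on the $(i+5)$-skeleton. Replace $\Phi$ by $\Phi-\Phi'$.
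\end{proof}

\subsection{Main result}

Let $\bar R=R_*/(p,v_1)=\F_p[v_2,\dots,v_n]$.

\begin{theorem}\label{thm:D}
Suppose $R$ is linear.
\begin{enumerate}
\item We have $gP(J)\subseteq a^3\Gamma_R$. Consequently $D(y)=gP(y)/a^3 \bmod (a,v_1)$ defines an additive map $D\colon J\to\bar R$ with $D(ey)=g(e)^pD(y)$.
\item For homogeneous $y\in J$ we can write
\[
P(y)=y^p+ay_1+a^2y_2+a^3e,\qquad y_1,y_2\in J,\quad e\in\Gamma,
\]
and then $D(y_2)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cO_R=\pi_*(K\otimes R)^\wedge_p$, and let $\cJ$ be the kernel of $g\colon\cO\to\cO_R$. For a complex oriented ring $A$, the module $K_*A=K_*\MU\otimes_{\MU_*}A_*$ is flat over $A_*$ by Landweber exactness. Thus $\cO_R$ is torsion-free, and $\cO_R/p^j=\cO/(J,p^j)$. Moreover $\cO_R/p$ is nonzero and flat over the domain $R_*/p$, which therefore injects into it. By induction on $j$,
\begin{equation}\label{eq:div}
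\text{an element of $\Gamma_R$ is divisible by $a^j$ if and only if its image lies in $p^j\cO_R$.}
\end{equation}

Let $y\in J_{2d}$, and take $f$ as in Proposition \ref{prop:six}. By Proposition \ref{prop:disk} it induces a map of $\Disk_6^{\B T}$-algebras
\[
f\colon A=(K\otimes\Sigma^\infty_+W_{2d})^\wedge_p\to(K\otimes E)^\wedge_p.
\]
The ring $H_*(W_{2d};\Q)$ is generated by Hurewicz classes, which $f$ sends into $J$. Since $K_*R$ is torsion-free, $f$ sends the augmentation ideal of $A_0$ into $\cJ$. This ideal is stable under $\psi$, and it contains a class $x$ with $f(x)=y\beta^{-d}$. Put $w=\psi(\beta)^df(\psi x)$. Theorem \ref{thm:cong}, with $k=3$ and $j=1,2$, gives
\begin{equation}\label{eq:w}
w\in\cJ,\qquad w\equiv\psi(y)\pmod{p^3},\qquad g\psi(w)\in p^6\cO_R.
\end{equation}
The first two statements and \eqref{eq:div} prove (1). They also show that $g\psi(\cJ)\subseteq p^3\cO_R$. The expansion in (2) exists by (1) and (P1).

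Put $w'=y^p+ay_1+a^2y_2\in\cJ$. Then $w-w'$ lies in $\cJ\cap p^3\cO=p^3\cJ$, so \eqref{eq:w} gives $g\psi(w')\in p^6\cO_R$. Now $g\psi(y)^p\in p^6\cO_R$, and $\psi(a)$ is a unit multiple of $p$. Hence
\[
g\psi(y_1)+g\psi(a)\,g\psi(y_2)\equiv0\pmod{p^5}.
\]
By \eqref{eq:p} we have $v_1^p\psi(a)\equiv p\equiv v_1a\pmod{p^2}$. Write $gP(y_i)=a^3c_i$. Multiplying by $v_1^p$ and using \eqref{eq:div}, we obtain
\[
v_1^pc_1+av_1c_2\equiv0\pmod{a^2}\quad\text{in }\Gamma_R.
\]
Since $\Gamma_R/a$ is a domain, $c_1=ac_1'$ for some $c_1'$. Then $c_2\equiv-v_1^{p-1}c_1'\pmod a$, so $D(y_2)=0$.
\end{proof}

\section{The Relation Killing \texorpdfstring{$v_{n+1}$}{v(n+1)}}

In this section $(p,n)$ is large, and $R$ is an $\E_3$-$E$-algebra form of $\BPn$ over a base. We show that the conclusion of Theorem \ref{thm:D} cannot hold. Let
\[
\fb=(v_2^{p^2},\dots,v_n^{p^2}),\qquad \mathcal{A}=\Gamma/(v_1,\fb,a^4).
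\]
We use the symbol $\fb$ for the ideal with these generators in any ring. By \eqref{eq:p}, in $\mathcal A$ we have $p=0$ if $p$ is odd, and $2=v_2a^3$ if $p=2$. In either case $pa=0$.

\subsection{The power operation on \texorpdfstring{$v_m$}{v(m)}}

Let $C(x,y)=((x+y)^p-x^p-y^p)/p$. Define elements $V_m=v_m^p+\epsilon_m$ of $\Z_{(p)}[v_2,v_3,\dots][a]/(pa,a^4)$, with the convention $v_1=0$, by
\begin{equation}\label{eq:rec}
\epsilon_1=av_2,\qquad \epsilon_m=av_{m+1}-av_2\,C(\epsilon_{m-1},v_{m-1}^p).
\end{equation}

\begin{lemma}\label{lem:formula}
Let $1\le m\le n+1$. If $p$ is odd, then $P(v_m)=V_m$ in $\mathcal A$. If $p=2$, then $P(v_m)=V_m+a^3(\tau v_m^2+v_2\tau_m^2)$ for some $\tau\in E_6$ and $\tau_m\in E_*$.
\end{lemma}

\begin{proof}
Write $F'=P_*F$ and $v_j'=P(v_j)$. Both group laws are $p$-typical, so $h(x)=\sum^{F'}a_ix^{p^i}$. By (P2), $a_0=a$, $a_1\equiv 1\pmod a$, and $a_i\in(a)$ for $i\ge2$.

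The equation $h(z)=0$ says more about $a_1$. For odd $p$, the series $x+_{F'}y$ is a unit multiple of $x+y$. So $az+a_1z^p\in az^{p^2}\Gamma'$, and $a_1\equiv1\pmod{a^{p+1}}$. For $p=2$ it gives $(1+a_1)a^2\in(v_1'a^4,a^5)$, where $v_1'\in(v_1,a)$. Thus in $\mathcal A$ we have $a_1=1$ for odd $p$, and $a_1=1+a^3\tau$ for $p=2$.

From now on we work in $\mathcal A$, where $v_1'\in(a)$. For $\alpha\in(a)$ we claim that
\begin{equation}\label{eq:add}
\alpha X+_{F'}\alpha' X=
\begin{cases}
(\alpha+\alpha')X&\text{if }\alpha'\in(a^2),\\
(\alpha+\alpha')X+_{F'}\bigl(-v_1'C(\alpha,\alpha')\bigr)X^p&\text{if }\alpha'^{\,p}=0.
\end{cases}
\end{equation}
Indeed, the series $(x+_{F'}y)-_{F'}(x+y)$ is the sum of $-v_1'C(x,y)/(1-p^{p-1})$ and of terms in $x^iy^j$ with $i,j\ge1$ and $i+j\ge2p-1$. In the first case all of these vanish. In the second case a term can survive only if $i\le3$ and $j\le p-1$. This leaves $x^3y^2$ for $p=3$, and $x^2y$ and $x^3y$ for $p=2$. The first two have coefficients divisible by $v_1'^2$, for degree reasons. The last has coefficient in $(2,v_1')$. So these terms vanish as well.

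The identity $h\circ[p]_F=[p]_{F'}\circ h$ reads
\[
\sum_{i,j\ge0}\nolimits^{F'}a_iv_j^{p^i}x^{p^{i+j}}=\sum_{i,j\ge0}\nolimits^{F'}v_j'a_i^{p^j}x^{p^{i+j}}.
\]
Reduce it modulo $x^{p^{n+2}+1}$, and put $X_m=x^{p^{m+1}}$. The terms with $i\ge2$ on the left then vanish. For odd $p$, the terms with $i\ne1$ on the right vanish too, leaving
\[
\sum_{m\ge1}\nolimits^{F'}\bigl(av_{m+1}X_m+_{F'}v_m^pX_m\bigr)=\sum_{m\ge1}\nolimits^{F'}v_m'X_m.
\]
Collect the left side using \eqref{eq:add}, in order of increasing $m$. We find $v_1'=av_2$. At stage $m$, the term $av_{m+1}X_m$ and the carry from stage $m-1$ add up to $\epsilon_mX_m$. Adding $v_m^pX_m$ gives $V_mX_m$, with carry $-av_2C(\epsilon_m,v_m^p)X_{m+1}$. No carry is needed at the last stage $m=n+1$. This proves the lemma for odd $p$.

For $p=2$, the right side also contains $(2+v_1'a^2)x^2$, which must vanish, and the terms $v_1'a_m^2X_m$ for $m\ge2$. The left side also contains the terms $a^3\tau v_m^2X_m$. All the extra coefficients lie in $(a^3)$, so by \eqref{eq:add} they do not affect the carries. Writing $a_m=a\tau_m$ for $m\ge 2$, and $\tau_1=0$, gives the stated formula.
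\end{proof}

\subsection{Applying the congruences}

Put $t=v_n$ and $s=v_{n-1}$, and give $v_j$ weight $p^j-1$. Let $G\in R_*$ be the image of $v_{n+1}$, so that
\[
y=v_{n+1}-G(v_1,\dots,v_n)\in J.
\]
Comparing weights shows that
\[
G=\varepsilon v_1t^p+\sum_{k=0}^{p-1}G_kt^k,
\]
where $\varepsilon$ is a scalar and the $G_k$ are polynomials in $v_1,\dots,v_{n-1}$. The polynomial $H=G_{p-1}$ has weight $p^n+p-2$, so its degree in $s$ is at most $p$.

A bar denotes reduction modulo $(p,v_1)$, and $[a^i]$ denotes the coefficient of $a^i$. Put $Y=V_{n+1}-G(V)$, where $G(V)=G(V_1,\dots,V_n)$. For $i=2,3$, the polynomial $[a^i]Y$ does not involve $v_{n+2}$. Define elements of $\bar R$ by
\[
r=[a^2]Y\big|_{v_{n+1}=\bar G},\qquad c=[a^3]Y\big|_{v_{n+1}=\bar G}.
\]

By \eqref{eq:rec}, $V_j$ involves only $v_2,\dots,v_{j+1}$, and it involves $v_{j+1}$ only through the term $av_{j+1}$. So for a polynomial $M$ in $v_1,\dots,v_j$, Taylor's formula gives
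\begin{equation}\label{eq:taylor}
M(V)=\sum_i(av_{j+1})^i\,(\partial^{[i]}_{v_j}M)(V|_{v_{j+1}=0}),
\end{equation}
where $\partial^{[i]}$ is the divided derivative. We also have
\begin{align}
\epsilon_n&=av_{n+1}-a^2v_2s^{p^2-p}t+a^3(\text{terms of degree at most $2$ in $t$}),\label{eq:en}\\
[a^2]V_{n+1}&=-v_2t^{p^2-p}v_{n+1},\notag\\
[a^3]V_{n+1}&=v_2^2s^{p^2-p}t^{p^2-p+1}-\tfrac{p-1}{2}v_2t^{p^2-2p}v_{n+1}^2.\notag
\end{align}
For $p=2$ the last term of the third line is absent, and $[a^3]\epsilon_n$ does not involve $t$.

\begin{lemma}\label{lem:boot}
If $R$ is linear, then $r\in\fb$ and $D(y)\in\fb$.
\end{lemma}

\begin{proof}
Let $\mathfrak B=(p,v_1)+\fb\subset R_*$, so that $\mathcal A/a^3=(E_*/\mathfrak BE_*)[a]/a^3$. By Lemma \ref{lem:formula}, the element $y_2$ of Theorem \ref{thm:D} is congruent to $[a^2]Y$ modulo $\mathfrak BE_*$. Expanding in powers of $y$, we get
\[
y_2\equiv r+\lambda y+\nu y^2\pmod{\mathfrak BE_*},
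\]
where $\lambda,\nu\in\bar R$ and, by \eqref{eq:taylor},
\[
\lambda=-v_2t^{p^2-p}-[a^1](\partial_tG)(V)\big|_{v_{n+1}=\bar G}.
\]
Applying $g$ shows that $r\in\fb$. Choose lifts of $\lambda$ and $\nu$ to $R_*$. Since $E_*=R_*\oplus J$, the element $y_2-\lambda y-\nu y^2$ lies in $J\cap\mathfrak BE_*=\mathfrak BJ$. Applying $D$ and using Theorem \ref{thm:D} gives
\begin{equation}\label{eq:lam}
\lambda^pD(y)\in(v_2^{p^3},\dots,v_n^{p^3}).
\end{equation}

Modulo $p$, the polynomial $\partial_tG$ has degree at most $p-2$ in $t$. So the second term of $\lambda$ has degree at most $p(p-2)+1<p^2-p$ in $t$. In each of its monomials, the part involving $v_2,\dots,v_{n-1}$ therefore has weight at least $(p^2-1)+(p^n-1)$. This exceeds the weight of $v_2^p\prod_{j=3}^{n-1}v_j^{p-1}$. Hence each such monomial is divisible by $v_2^{p+1}$, or by $v_j^p$ for some $3\le j\le n-1$.

Put $\Pi=\prod_{j=2}^nv_j^{p^2-p}$. It follows that
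\[
\frac{\Pi}{v_2t^{p^2-p}}\cdot\lambda\equiv-\Pi\pmod{\fb}.
\]
Taking $p$th powers and using \eqref{eq:lam}, we obtain $\Pi^pD(y)\in(v_2^{p^3},\dots,v_n^{p^3})$. This says that $D(y)\in\fb$.
\end{proof}

\begin{lemma}\label{lem:contra}
If $r\in\fb$, then the coefficient of $t^{p^2-p+1}$ in $c$ does not lie in $\fb$.
\end{lemma}

\begin{proof}
We substitute $v_{n+1}=\bar G$ throughout. Degrees are degrees in $t$ unless we say otherwise. By \eqref{eq:taylor}, $[a^i]G_k(V)$ has degree at most $i$.

\emph{Odd primes.} The term $\varepsilon V_1V_n^p=\varepsilon av_2t^{p^2}$ of $G(V)$ contributes to neither $r$ nor $c$. Let $\fb'=\fb$ if $n=3$, and let $\fb'=\fb+(v_2^{p^2-1})$ if $n\ge4$. We first show that
\begin{equation}\label{eq:Gk}
\bar G_k\in\fb'\qquad\text{for }2\le k\le p-1.
\end{equation}
If $n=3$, the weight of $G_k$ is not a multiple of $p^2-1$, so $\bar G_k=0$.

Suppose $n\ge4$. Since $\epsilon_n$ has degree at most $p-1$, the terms of degree greater than $p^2-p$ in $[a^2]G(V)$ are those of $t^{p^2-p}[a^2]H(V)$. The coefficients of $t^{p^2-p+k}$ in $r$ therefore give
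\[
v_2\bar G_k\in\fb\quad(3\le k\le p-1),\qquad v_2\bar G_2+(\partial_s^{[2]}\bar H)^p\in\fb.
\]
It remains to see that $(\partial_s^{[2]}\bar H)^p\in\fb$. For $p\ge5$, the first relation gives $\bar H\in\fb'$. So every monomial of $\partial_s^{[2]}\bar H$ has an exponent at least $p^2-3\ge p$, as needed. For $p=3$ we have $G_2=H$, and $\partial_s^{[2]}\bar H$ is the coefficient $\bar H_2$ of $s^2$ in $\bar H$. The coefficient of $s^2$ in the second relation gives $v_2\bar H_2\in\fb$, and hence $\bar H_2^3\in\fb$. This proves \eqref{eq:Gk}.

Now work modulo $\fb'$. By \eqref{eq:en} and \eqref{eq:Gk}, $[a^i]\epsilon_n$ has degree at most $i$. So $[a^3]G(V)$ is the sum of $t^{p^2-p}[a^3]H(V)$ and terms of degree at most $p(p-2)+3\le p^2-p$. Also $t^{p^2-2p}\bar G^2$ has degree less than $p^2-p$. The coefficient of $t^{p^2-p+1}$ in $c$ is therefore
\[
v_2^2s^{p^2-p}-[a^2](\partial_sH)(V|_{t=0})\pmod{\fb'}.
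\]
Modulo $p$, the polynomial $\partial_sH$ has degree at most $p-2$ in $s$. The element $V_{n-1}$ has degree $p$ in $s$, and $[a^i]V_j$ has degree at most $i$ in $s$ for $j\le n-2$. So the second term has degree at most $p(p-2)+2<p^2-p$ in $s$, and it cannot cancel the first. Finally, $v_2^2s^{p^2-p}\notin\fb'$, including when $n=3$ and $s=v_2$.

\emph{The prime $2$.} Here $n\ge5$. Put $u=v_{n-2}$, which is different from $v_2$. Comparing weights gives
\[
H=\varepsilon'v_1^2s^2+H_1s+H_0,\qquad \bar H_1=\mu v_2u^2+H_{11}u+H_{10},
\]
where $\varepsilon'$ and $\mu$ are scalars, $H_0$ and $H_1$ do not involve $s$, and $H_{10}$ and $H_{11}$ do not involve $u$.

We compute the coefficient of $t^3$ in $Y$, ignoring terms of order less than $2$ in $a$.
\begin{itemize}
\item By \eqref{eq:en}, $V_{n+1}$ contributes $a^2v_2\bar H+a^3v_2^2s^2$.
\item The term $\varepsilon V_1V_n^2$ involves only even powers of $t$.
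\item The element $H(V)$ has degree at most $1$, with linear coefficient $aH_1(V)$. So $H(V)V_n$ contributes $aH_1(V)$.
\item The term $G_0(V)$ contributes $a^3(\partial_s^{[3]}\bar G_0)^2$, in which all exponents of $s$ are multiples of $8$.
\end{itemize}
By \eqref{eq:taylor}, the coefficient of $as$ in $H_1(V)$ is $H_{11}^2$, and the coefficient of $a^2s^2$ is $\mu v_2^2$. Thus the monomial $v_2^2u^2st^3$ has coefficient $\mu$ in $r$, and the monomial $v_2^2s^2t^3$ has coefficient $1+\mu$ in $c$. Neither monomial lies in $\fb$. So $r\in\fb$ forces $\mu=0$, and the lemma follows.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:nolinear}
If $(p,n)$ is large, then no $\E_3$-algebra form of $\BPn$ over a base is linear.
\end{theorem}

\begin{proof}
Suppose $R$ is linear. For odd $p$, Lemma \ref{lem:formula} gives $D(y)\equiv c\pmod\fb$. This contradicts Lemmas \ref{lem:boot} and \ref{lem:contra}.

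For $p=2$ there are two further contributions to $D(y)$ modulo $\fb$. The first comes from the constant term of $Y$, whose image under $g$ is
\[
G(0,v_2,\dots,v_n)^2-G(0,v_2^2,\dots,v_n^2)=2\delta=a^3v_2\delta.
\]
Here $\delta$ has degree at most $2$ in $t$. The second comes from the corrections in Lemma \ref{lem:formula}. The image of $\tau$ in $\bar R$ is a scalar multiple of $v_2$, and the corrections enter $G(V)$ multiplied by the squares $(\partial_{v_j}\bar G)^2$. So this contribution is $v_2$ times a square. Neither contribution affects the coefficient of $t^3$, and the same contradiction results.
\end{proof}

\section{Adams Operations}

\subsection{Review of obstruction theory}

Let $R$ be an $\E_3$-$\MU$-algebra form of $\BPn$. Write $\cU$ for its $\E_2$-$\MU$-enveloping algebra and $\mathbb L$ for its $\E_2$-cotangent complex over $\MU$. There is a cofiber sequence of $\cU$-modules \cite[Theorem 2.26]{Francis}
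\[
\cU\to R\to\Sigma^2\mathbb L.
\]
Hahn and Wilson \cite[\S2.5]{HW} prove that $\cU_*$ is a polynomial $R_*$-algebra on classes of positive even degree, with finitely many in each degree.

Let $R'$ be a connective $\E_2$-$\MU$-algebra. Its Postnikov tower consists of square-zero extensions \cite[7.4.1.28]{HA}. So the obstruction to lifting a map $R\to\tau_{<i}R'$ to $\tau_{\le i}R'$, for $i>0$, lies in
\begin{equation}\label{eq:obs}
\pi_0\,\mathrm{map}_{\Z_{(p)}}\bigl(\Z_{(p)}\otimes_{\cU}\mathbb L,\ \Sigma^{i+1}R'_i\bigr).
\end{equation}
We will show that these obstructions can be computed rationally.

Choose a regular sequence of homogeneous generators $y_\alpha$ for $J$. Let $X=\prod_\alpha K(\Q,|y_\alpha|)$, and let $\xi\colon\B X\to\B\SL_1\MU_\Q$ be the infinite loop map determined by the $y_\alpha$. Its Thom spectrum $M$ is an $\E_\infty$-$\MU_\Q$-algebra with $M_*=(\MU_*/J)\otimes\Q$.

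\begin{lemma}\label{lem:rational}
There is an equivalence $M\simeq R_\Q$ of $\E_2$-$\MU_\Q$-algebras. Moreover, every $\E_2$-$\MU_\Q$-algebra map $M\to\tau_{<i}M$ lifts to $\tau_{\le i}M$, for $i>0$.
\end{lemma}

\begin{proof}
The rational space $\B^3Q_{R_\Q}$ has even homotopy groups, so it is a product of Eilenberg--Mac Lane spaces. Choose a map $\B^4X\to\B^3Q_{R_\Q}$ sending the fundamental classes to the $y_\alpha$. Its composite to $\B^4\SL_1\MU_\Q$ induces the same map on homotopy groups as $\B^3\xi$. These two maps become homotopic after looping once, since looping kills decomposable cohomology classes. So $\xi$ has an $\E_2$-lift to $Q_{R_\Q}$. Construction \ref{con:Q} gives an $\E_2$-map $M\to R_\Q$, which is an isomorphism on homotopy groups.

For an $\E_\infty$-$M$-algebra $A$, the Thom isomorphism \cite[Corollary 3.18]{ACB} naturally identifies the space of $\E_2$-$\MU_\Q$-algebra maps $M\to A$ with $\mathrm{Map}_*(\B^3X,\B^2\SL_1A)$. The second statement follows, because the map of rational spectra $\mathrm{sl}_1\tau_{\le i}M\to\mathrm{sl}_1\tau_{<i}M$ has a section.
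\end{proof}

\begin{lemma}\label{lem:free}
The homotopy groups of $\Z_{(p)}\otimes_{\cU}\mathbb L$ are finitely generated and free.
\end{lemma}

\begin{proof}
The K\"unneth spectral sequence for $\Z_{(p)}\otimes_{\cU}R$ starts from an exterior algebra over $\Z_{(p)}$ on classes of filtration $1$. By Lemma \ref{lem:rational}, its rationalization is the K\"unneth spectral sequence of a pushout of $\E_\infty$-rings. That spectral sequence is multiplicative, so it collapses. The integral one is torsion-free, so it collapses too. Finally, $\Z_{(p)}\otimes_{\cU}\Sigma^2\mathbb L$ is obtained from $\Z_{(p)}\otimes_{\cU}R$ by removing the bottom copy of $\Z_{(p)}$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:unique}
Let $R$ and $R'$ be $\E_3$-$\MU$-algebra forms of $\BPn$ whose units have the same kernel on homotopy groups. Then $R\simeq R'$ as $\E_2$-$\MU$-algebras.
\end{theorem}

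\begin{proof}
We lift the truncation map $R\to\Z_{(p)}=\tau_{\le0}R'$ through the Postnikov tower of $R'$. By Lemma \ref{lem:free}, the group \eqref{eq:obs} injects into the corresponding group for $R'_\Q$. The image of our obstruction is the obstruction to lifting $R_\Q\to\tau_{<i}R'_\Q$ to $\tau_{\le i}R'_\Q$. By Lemma \ref{lem:rational}, both $R_\Q$ and $R'_\Q$ are equivalent to $M$, and this rational obstruction vanishes.

In the limit we obtain a map of $\E_2$-$\MU$-algebras $R\to R'$. It is an equivalence, since both sides have homotopy ring $\MU_*/J$.
\end{proof}

\begin{corollary}\label{cor:e2}
Every $\E_3$-$\MU$-algebra form $R$ of $\BPn$ admits an $\E_2$-Adams operation. For the resulting action of $\Z$, the spectrum $R^{h\Z}$ is an $\E_2$-ring and $\mathrm{K}(R^{h\Z})$ is an $\E_1$-ring.
\end{corollary}

\begin{proof}
The ideal $J$ is homogeneous, so $\Psi$ preserves it. Apply Theorem \ref{thm:unique} to $R'=\Psi^*R$.
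\end{proof}

\begin{corollary}\label{cor:e3}
If $(p,n)$ is large, then no $\E_3$-$\MU$-algebra form of $\BPn$ admits an $\E_3$-Adams operation.
\end{corollary}

\begin{proof}
Combine Lemma \ref{lem:linear}(1) with Theorem \ref{thm:nolinear}.
\end{proof}

\begin{warning}
The operation in Corollary \ref{cor:e2} depends on choices, and we have not compared it with the one in \cite{BHLS}. Corollary \ref{cor:e3} concerns operations compatible with $\Psi$. It does not address automorphisms of the underlying $\E_3$-ring alone.
\end{warning}

\section{Higher Commutativity}\label{sec:e5}

To apply Theorem \ref{thm:nolinear} to an $\E_5$-ring, we need a base over which it is an algebra.

\begin{construction}
A complex orientation of $\mathrm{ku}$ gives an infinite loop map $W_2\to\Omega^\infty\Sigma^2\mathrm{ku}=\mathrm{BU}$. Let $\MW$ be its Thom spectrum. The coordinate $\mathbb{CP}^\infty\to W_2$ lifts the reduced tautological line bundle, so $\MW$ is complex orientable. It is therefore a retract of $\MU\otimes\MW\simeq\MU\otimes\Sigma^\infty_+W_2$. By Theorem \ref{thm:wilson}, $\MW$ is a base.
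\end{construction}

Let $L$ be a Lubin--Tate theory of height $n\ge 1$ over $\overline{\F}_p$, with its $\E_\infty$-structure and maximal ideal $\mathfrak m$.

\begin{lemma}\label{lem:LT}
If $R$ is an $\E_5$-ring form of $\BPn$, then there is an $\E_5$-map $R\to L$ which is injective on homotopy groups.
\end{lemma}

\begin{proof}
By Landweber exactness, $L_*R$ is flat over $R_*$. So $p,v_1,\dots,v_{n-1}$ is a regular sequence on it, and this sequence generates $\mathfrak mL_*R$. The quotient classifies isomorphisms between two formal groups of height $n$. By Lazard's theorem, its degree zero part is the ring of locally constant $\overline{\F}_p$-valued functions on a nonempty profinite set. The homotopy of $L_{K(n)}(L\otimes R)$ is the $\mathfrak m$-adic completion of $L_*R$, so the idempotents of the quotient lift to it.

Choose a point of the profinite set, invert the idempotents that are nonzero there, and $K(n)$-localize. The result is an $\E_5$-$L$-algebra whose unit is an equivalence modulo $\mathfrak m$, and hence an equivalence. This gives an $\E_5$-map $R\to L$. It sends $p,v_1,\dots,v_{n-1}$ to a regular system of parameters, up to units, and it sends $v_n$ to a unit. So it is injective in each degree.
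\end{proof}

\begin{theorem}\label{thm:e5}
If $(p,n)$ is large, then no form of $\BPn$ is an $\E_5$-ring.
\end{theorem}

\begin{proof}
Suppose $R$ is one. We will construct an $\E_5$-map $\MW\to R$. Apply Construction \ref{con:Q} over the sphere spectrum. We must lift
\[
\B^5W_2=W_7\to\B^6\GL_1\mathbb S
\]
to $\B^5Q_R$. For $i>0$, the fiber of $\B^5Q_R\to\B^6\GL_1\mathbb S$ has $\pi_{i+5}=R_i$. So the obstruction to extending a partial lift over a cell of dimension $i+6$ is an element $o\in R_i$.

Consider the composite
\[
R_i\to L_i\to\pi_{i+5}\B^5Q_L.
\]
It sends $o$ to the composite of the attaching map of the cell with a map to $\B^5Q_L$, which is an infinite loop space. By Theorem \ref{thm:wilson}, the attaching map is zero in homology, so it is stably torsion. Hence the image of $o$ is torsion. The first map above is injective by Lemma \ref{lem:LT}. The kernel of the second is a quotient of the finite group $\pi_i\mathbb S$. So $o$ is torsion, and therefore $o=0$.

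The resulting $\E_5$-map makes $R$ an $\E_4$-$\MW$-algebra form of $\BPn$. By Lemma \ref{lem:linear}(2) it is linear, contradicting Theorem \ref{thm:nolinear}.
\end{proof}

\end{document}
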